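# Small eigenvalues and collapse on manifolds of Kähler type

Claude

*Autonomous unpublished manuscript*

## Introduction

A basic problem in spectral geometry is to bound the first eigenvalue of a compact manifold from below by a few coarse invariants. For functions, curvature and diameter suffice.

**Theorem 1** ([Gr], [LY]). *If a closed connected $n$-manifold satisfies $\mathrm{Ric}\ge -ag$ and $\operatorname{diam}\le D$, then the first positive eigenvalue of its Laplacian on functions is at least $c(n,a,D)>0$.*

For differential forms, a third invariant is needed in general. Write $\lambda_{p,1}(M,g)$ for the first positive eigenvalue of the Hodge Laplacian $\Delta=d\delta+\delta d$ on $p$-forms. Write $\mathcal M(n,a,D)$ for the class of closed connected Riemannian $n$-manifolds with sectional curvature $|K|\le a$ and diameter at most $D$.

**Theorem 2** ([Ch], [Pe], [CC1]). *Let $v>0$. The members of $\mathcal M(n,a,D)$ with volume at least $v$ fall into finitely many diffeomorphism types. They satisfy $\lambda_{p,1}\ge c(n,a,D,v)>0$ for all $p$.*

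Both conclusions fail without the volume bound. In particular, Colbois and Courtois [CC1] found collapsing sequences in $\mathcal M(n,a,D)$ along which $\lambda_{p,1}\to0$. These are called *small eigenvalues*. They lead to the following problem, which is central to Jammes's thesis [Ja1] and his survey [Ja2].

**Question 3.** *How does the topology of a collapsing manifold govern the existence of small eigenvalues?*

The known answers are mostly phrased in terms of a given collapsing fibration. Circle bundles are treated in [CC2]. For a collapse onto a smooth base, Lott [Lo1] showed that a small eigenvalue has one of three causes: the fibre is not a torus, the monodromy is not semisimple, or the Leray spectral sequence does not degenerate. He studied singular limits in [Lo2]. Jammes [Ja1] showed that semisimplicity excludes small eigenvalues of invariant forms on homogeneous torus bundles over the circle. He also proved $\lambda_{1,1}\ge c\operatorname{Vol}^2$ for principal torus bundles collapsing onto a fixed base. Recent lower bounds such as [HM] and [BMT] weaken the curvature hypothesis, but exclude collapse.

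We show that a condition on the homotopy type removes the volume from Theorem 2 altogether.

**Definition 4.** *A closed connected oriented manifold $M$ of dimension $n=2m$ is a* Lefschetz manifold *if there is a class $w\in H^2(M;\mathbb R)$ with $w^m\ne0$ such that*
$$w^{m-1}:H^1(M;E)\longrightarrow H^{2m-1}(M;E)$$
*is injective for every semisimple flat real vector bundle $E$.*

This property is a homotopy invariant. The main examples come from the hard Lefschetz theorem with local coefficients.

**Theorem 5** ([Co]; [Si], §2). *Every compact connected Kähler manifold is a Lefschetz manifold.*

Our results are the following.

**Theorem 6.** *There is a constant $c(n,a,D)>0$ such that every Lefschetz manifold $(M,g)\in\mathcal M(n,a,D)$ satisfies*
$$\lambda_{p,1}(M,g)\ge c(n,a,D)\qquad\text{for all }p.$$
*In particular, this holds whenever $M$ is homotopy equivalent to a compact Kähler manifold.*

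**Theorem 7.** *There are positive constants $a',D',v$, depending only on $n,a,D$, such that every Lefschetz manifold in $\mathcal M(n,a,D)$ carries a metric $\tilde g$ with*
$$|K(M,\tilde g)|\le a',\qquad \operatorname{diam}(M,\tilde g)\le D',\qquad \operatorname{Vol}(M,\tilde g)\ge v.$$
*Hence $\mathcal M(n,a,D)$ contains only finitely many diffeomorphism types of manifolds homotopy equivalent to compact Kähler manifolds.*

**Remark 8.** The metric $g$ is arbitrary. If it is Kähler, then $\Delta=2\Delta_{\bar\partial}$. Theorem 6 then says that every $\bar\partial$-exact form $\alpha$ can be written $\bar\partial\beta$ with $\|\beta\|_2\le C(n,a,D)\|\alpha\|_2$.

**Remark 9.** Fang and Rong [FR] proved finiteness for symplectic manifolds with finite fundamental group, which cannot collapse at all with these bounds. Kähler manifolds with infinite fundamental group can collapse, and the limit may be singular. For example, let $\mathbb Z^2$ act on $S^2\times\mathbb C$ by irrational rotations about one axis and by short translations. The quotient is close to an interval. For infinite fundamental groups, both theorems are new to our knowledge.

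**Remark 10.** Several ideas are borrowed. The Lefschetz argument of Section 2 adapts to local coefficients an argument known for circle actions ([Mc], [LO]) and nilmanifolds [BG]. Our treatment of singular orbits is inspired by the polarizations of Cheeger and Rong [CR]. Bounded integer traces and the Jordan–Zassenhaus theorem are combined as in Deligne [De].

Section 1 tests the hypotheses on examples and recalls the structure of collapsed manifolds. In Section 2 we show that collapsed directions which cannot be detected by closed twisted $1$-forms must have zeros. In Section 3 we deduce that the fibres of the collapse are tori with semisimple monodromy. In Section 4 we expand these tori without changing the local geometry. Section 5 compares the spectra before and after expansion, and proves Theorems 6 and 7.

## 1. Collapsing and small eigenvalues

### 1.1. Examples

**Example 1.1.** A symplectic structure is not enough. Let $H_l$ be the circle bundle over $T^2$ with a connection form satisfying $d\theta=l\,dx\wedge dy$, where $l\ge1$. For $0<\varepsilon\le1$, the metrics $dx^2+dy^2+(\varepsilon/l)^2\theta^2$ have uniformly bounded curvature and diameter, and $\Delta\theta=\varepsilon^2\theta$. The manifolds $H_l\times S^1$ carry the symplectic forms $dx\wedge\theta+dy\wedge dt$. They have small eigenvalues, and the torsion $\mathbb Z/l$ of their first homology distinguishes them.

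**Example 1.2.** Constant coefficients are not enough in Definition 4. In [Ja1, §2.7.1], a small eigenvalue on $2$-forms is produced on the mapping torus $M$ of a matrix in $\mathrm{SL}_4(\mathbb Z)$. This matrix has two Jordan blocks of size two, with eigenvalues $e^{\pm\lambda}\ne1$, so it preserves a linear symplectic form $\omega_0$. Let $y$ be the coordinate on the base circle. Then $\omega_0+dy\wedge dt$ is symplectic on $M\times S^1$. Since $H^1(M\times S^1)$ is spanned by $dy$ and $dt$, the condition of Definition 4 holds for trivial $E$.

**Example 1.3.** The upper curvature bound is needed in both theorems. The projective bundles $\mathbb P(\mathcal O\oplus\mathcal O(l))$ over $\mathbb{CP}^2$ are quotients $(S^5\times S^2)/S^1$, so they have metrics with $K\ge0$ and diameter $1$. Their first Pontryagin class is $3+l^2$ times a primitive class, so they represent infinitely many diffeomorphism types.

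For Theorem 6, consider the circle action $[z_0:tz_1:t^2z_2]$ on $\mathbb{CP}^2$. Its quotient is $S^3$, so $H^3(\mathbb{CP}^2/S^1)\to H^3(\mathbb{CP}^2)$ has a kernel. By [Lo3], shrinking the orbits produces a small eigenvalue with curvature bounded below.

### 1.2. The structure of a collapse

We use the equivariant fibration theorem in the following form.

**Theorem 1.4** ([Fu]; [CFG], Theorems 1.12 and 2.6 and §§3–4; see also [Lo2]). *Let $(M_i,g_i)$ be oriented manifolds in $\mathcal M(n,a,D)$ whose volumes tend to $0$. Let $P_i\to M_i$ be their oriented frame bundles, with group $G=\mathrm{SO}(n)$. After passing to a subsequence, there are a closed connected Riemannian $G$-manifold $Y$, a constant $C$, numbers $\varepsilon_i\to0$, $G$-invariant metrics on $P_i$, and $G$-equivariant fibre bundles $f_i:P_i\to Y$ with the following properties.*

1. *The fibres are nilmanifolds $\Gamma_i\backslash N_i$ of positive dimension. The structure group and $G$ act on them by affine maps.*
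2. *The metric of $P_i$ is invariant under the local action of $N_i$. In particular, it is left-invariant on the fibres. The fibres have diameter at most $\varepsilon_i$.*
3. *The curvature of $P_i$, the second fundamental forms of the fibres, and the curvature of the horizontal distribution are bounded by $C$. The differential $df_i$ is $C$-bi-Lipschitz on horizontal spaces. For $X\in\mathfrak g$ and $u\in P_i$, we have $C^{-1}|X|\le|X(u)|\le C|X|$.*
4. *The quotient metric on $M_i$ lies between $\frac12g_i$ and $2g_i$, and has $|K|\le C$.*

Here $\mathfrak g$ carries a fixed bi-invariant norm.

Until the end of Section 5.1, we fix such a sequence of Lefschetz manifolds. We write $g$ for the quotient metric and omit the index $i$. The words *bounded* and *fixed*, and the positive constants $c,C$, always mean independent of $i$. We pass to subsequences freely.

### 1.3. The central torus

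The centres of the Lie algebras of the fibres form a vector bundle $Z\to Y$. It contains the bundle of lattices $\Lambda=\log(\Gamma\cap Z(N))$, which makes it flat. A flat subbundle is called *rational* if it is spanned by lattice vectors.

The torus $T_y=Z_y/\Lambda_y$ acts freely on $f^{-1}(y)$. A local flat section $\xi$ of $Z$ defines a Killing field $\kappa\xi$ on $P$. Its norm is constant on each fibre, and we denote this norm by $|\xi|$.

If $U$ is the horizontal lift of a vector field on $Y$, then $[U,\kappa\xi]=0$. Hence $U|\xi|^2=-2\langle \mathrm{II}(\kappa\xi,\kappa\xi),U\rangle$, and therefore
$$\text{parallel transport in $Z$ along a path of length $\ell$ has norm at most $e^{C\ell}$.}\tag{1.5}$$

The group $G$ is connected and permutes the lattices continuously. It therefore acts on $Z$ by parallel transport along its orbits. In particular, it preserves all flat subbundles and commutes with all flat morphisms.

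It follows that every flat bundle $E$ obtained from $Z$ by taking subbundles, quotients, sums and duals pulls back to $P$ and descends to $M$. We keep the same letter for it. Its monodromy group is the same over $M$ and over $Y$, since $\pi_1(P)$ surjects onto both fundamental groups. The fields $\kappa\xi$ descend to commuting local Killing fields on $M$, and we also write $\kappa:Z\to TM$ for the resulting bundle map.

Let $\hat Y\to Y$ be the Galois covering defined by the monodromy of $\Lambda/3\Lambda$. The action of $G$ lifts to it. Its degree is bounded, so we may assume that it is fixed. Let $\hat P$ be the pullback of $P$, and put $\hat M=\hat P/G$.

Minkowski's lemma says that a finite group of integer matrices which is trivial modulo $3$ is trivial. It applies over $\hat Y$ to $\Lambda$, and also to its intersection with any rational flat subbundle defined over a subset. The monodromy along a $G$-orbit is a quotient of a compact stabilizer, hence finite. So $\Lambda$ is trivial over a tubular neighbourhood of each orbit in $\hat Y$. Thus $\hat M$ is covered by finitely many open sets on which $T$ is an ordinary torus acting isometrically.

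By the *strata* of $Y$ or $\hat Y$, we mean the connected components of the orbit type submanifolds. There are finitely many of them.

**Fact 1.6.** *For $y\in Y$, the identity component of the stabilizer $G_y$ is a torus, and there is an injective linear map $j_y:\mathfrak g_y\to Z_y$ with these properties.*

1. *We have $C^{-1}|X|\le|j_yX|\le C|X|$, and $j_yX\in\Lambda$ if and only if $\exp X=1$.*
2. *If $x\in M$ is the image of a point of $f^{-1}(y)$, then $\ker\kappa_x=j_y(\mathfrak g_y)$. Every nonzero lattice vector in this kernel has length at least $c$.*
3. *The spaces $j_y(\mathfrak g_y)$ form a flat subbundle along each stratum.*

*The same statements hold on the coverings.*

**Proof.** The identity component of the affine group of $\Gamma\backslash N$ is $N/(\Gamma\cap Z(N))$. Its compact connected subgroups lie in $T_y$, because $N/Z(N)$ has no nontrivial compact subgroup. Since $G$ acts freely on $P$, we obtain an embedding $G_y^0\to T_y$. Let $j_y$ be its differential. The first assertion follows from Theorem 1.4(3).

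If $\kappa\xi(u)=X(u)$ for some $u\in f^{-1}(y)$ and $X\in\mathfrak g$, then $X\in\mathfrak g_y$ and $\xi=j_yX$. This identifies the kernel. The lower bound holds because nonzero solutions of $\exp X=1$ are bounded away from $0$.

Finally, along a connected submanifold with constant stabilizer, $j_y$ varies continuously and sends the integer lattice into $\Lambda$. So it is flat there. The slice theorem and $G$-invariance give the third assertion. ∎

## 2. Topology of the collapsed directions

### 2.1. The inessential part

Let $E$ be one of the flat bundles considered above. The local torus actions lift to $E$, since they act trivially on the $E$-factor of $f^*E$. We can therefore average $E$-valued forms over $T$. This operation is canonical on $\hat M$, so it descends to $M$. It commutes with $d$, and on real forms it commutes with $\Delta$. Forms equal to their average are called *invariant*.

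Averaging induces the identity on $H^*(M;E)$. Indeed, its kernel is an acyclic complex over every invariant open set on which $T$ is an ordinary torus. The Mayer–Vietoris argument, with an invariant partition of unity, gives acyclicity over $\hat M$. Averaging over the deck group gives it over $M$.

Let $\tau\in\Omega^1(M;E)$ be closed and invariant. By Cartan's formula, $\tau\kappa:Z\to E$ is a flat morphism. For $\xi\in\Lambda_y$, the vector $\tau(\kappa\xi)$ is the period of $\tau$ on the loop $\exp\xi\in\Gamma=\pi_1(f^{-1}(y))$. In particular, $\tau\kappa$ depends only on the class of $\tau$.

**Definition 2.1.** *The* inessential part *$Z^0\subset Z$ is the intersection of the kernels of all the morphisms $\tau\kappa$. Here $E$ ranges over the semisimple rational subquotients of $Z$, and $\tau$ ranges over the closed invariant $E$-valued $1$-forms on $M$.*

Rational classes span $H^1(M;E)$ and have rational periods, so $Z^0$ is a rational flat subbundle. It contains $\ker\kappa_x$ for every $x$. It also contains every $\xi\in\Lambda$ with $\exp\xi\in[\Gamma,\Gamma]$, because $f^*E$ is trivial on each fibre and periods vanish on commutators.

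### 2.2. Zeros of inessential vector fields

Let $W\subset Z$ be a rational flat subbundle. For $x\in\hat M$, put
$$\mathfrak t_x=W_x\cap\ker\kappa_x,\qquad \hat M_r=\{x:\dim\mathfrak t_x=r\}.$$
By the slice theorem for torus actions, the set $\{\dim\mathfrak t\le r\}$ is open, and $\hat M_r$ is a closed invariant submanifold of it. Along $\hat M_r$, the spaces $\mathfrak t_x$ form a rational flat subbundle.

The following proposition is the only place where the Lefschetz hypothesis is used.

**Proposition 2.2.** *Suppose that $W\subset Z^0$ is nonzero, rational and semisimple. Then there are $r\ge1$ and a component $S$ of $\hat M_r$ such that, for $x\in S$, the values at $x$ of the flat sections of $W|_S$ are exactly the vectors of $\mathfrak t_x$.*

Let $\omega$ be an invariant closed form representing $w$. The proof rests on two facts.

**Fact 2.3.** *There is an invariant section $\varphi$ of $W^*$ over $M$ such that $\iota_{\kappa\xi}\omega=d\langle\varphi,\xi\rangle$ for every local flat section $\xi$ of $W$.*

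**Proof.** The formula $\mu(\xi)=\iota_{\kappa\xi}\omega$ defines a closed invariant form $\mu\in\Omega^1(M;W^*)$. Let $\tau\in\Omega^1(M;W)$ be closed and invariant. Write $\tau=\sum\tau^b\xi_b$ in a local flat frame. Contracting the zero form $\tau^b\wedge\omega^m$ with $\kappa\xi_b$ and summing over $b$ gives
$$m\,\langle\tau\wedge\mu\rangle\wedge\omega^{m-1}=\operatorname{tr}(\tau\kappa|_W)\,\omega^m.$$
The right side vanishes because $W\subset Z^0$.

Every class in $H^1(M;W)$ has an invariant representative. Poincaré duality therefore gives $w^{m-1}[\mu]=0$. Since $W^*$ is semisimple, Definition 4 gives $[\mu]=0$. Average a primitive of $\mu$ to obtain $\varphi$. ∎

**Fact 2.4.** *Suppose that, for every $r\ge1$, the bundle $W$ has at least $r+1$ independent flat sections over each component of $\hat M_r$. Then there is a form $\theta\in\Omega^1(\hat M;W)$, invariant under the subtorus defined by $W$, such that near every point some nonzero flat section $\xi$ satisfies $\theta(\kappa\xi)=\xi$.*

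**Proof.** In this proof, invariance refers to that subtorus. Let $U_0=\hat M_0$. For $r\ge1$, let $U_r$ be an invariant tubular neighbourhood of $\hat M_r$ inside $\{\dim\mathfrak t\le r\}$. Each component of $U_r$ carries at least $r+1$ independent flat sections of $W$.

We choose flat sections $\xi_r$ on $U_r$, successively for $r=1,2,\dots$, so that for all $x\in U_r$,
$$\xi_r(x)\notin\mathfrak t_x+\operatorname{span}\{\xi_s(x):1\le s<r,\ x\in U_s\}.\tag{2.5}$$
To see that this is possible, note that $x\in U_s$ implies $s\ge\dim\mathfrak t_x$. So the subspace on the right has dimension at most $r$. In a countable family of flat charts covering $U_r$, it takes only countably many values, because $\mathfrak t_x$ is rational and the $\xi_s$ are flat. On each component of $U_r$, condition (2.5) thus excludes only countably many proper subspaces of the space of flat sections.

By (2.5), the vectors $\kappa\xi_r(x)$, for those $r\ge1$ with $x\in U_r$, are linearly independent.

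Choose invariant compact sets $B_r\subset U_r$ whose interiors cover $\hat M$. We seek an invariant $\theta$ satisfying
$$\theta\kappa|_W=\mathrm{id}\ \text{ on }B_0,\qquad \theta(\kappa\xi_r)=\xi_r\ \text{ on }B_r\quad(r\ge1).\tag{2.6}$$
These conditions are affine. By an invariant partition of unity, it suffices to satisfy them near the orbit of each point $x$.

If $x\in\hat M_0$, work inside $\hat M_0$ and put $W'=W$. Otherwise, let $W'$ be the span of the $\xi_r$ with $x\in B_r$. In this case, work in an invariant neighbourhood contained in the corresponding $U_r$ and disjoint from all the other $B_r$, including $B_0$.

In both cases $\kappa$ is injective on $W'$. Orthogonal projection onto $\kappa W'$, followed by $(\kappa|_{W'})^{-1}$, is an invariant local solution of (2.6). The resulting global solution has the required property in the interior of every $B_r$. ∎

**Proof of Proposition 2.2.** Suppose that the hypothesis of Fact 2.4 holds. On $\hat M$, put
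$$\omega'=\omega+d\langle\varphi,\theta\rangle.$$
Let $\xi$ be a nonzero local flat section with $\theta(\kappa\xi)=\xi$. Then $\kappa\xi\ne0$, and Cartan's formula gives
$$\iota_{\kappa\xi}\omega'=d\langle\varphi,\xi\rangle-d\langle\varphi,\theta(\kappa\xi)\rangle=0.$$
So $\omega'^m$ vanishes identically. This contradicts $\int_{\hat M}\omega^m\neq0$.

Hence, for some $r\ge1$, some component $S$ of $\hat M_r$ carries at most $r$ independent flat sections of $W$. It remains to show that the rank $r$ bundle $\mathfrak t|_S$ has trivial monodromy.

Lift a loop in $S$ to a loop in $\hat P$, which is possible because $G$ is connected. Transport a lattice vector $\xi\in\mathfrak t$ along it. The element $X=j^{-1}\xi\in\mathfrak g$ varies continuously and satisfies $\exp X=1$. The norms of such elements form a discrete set, so $|X|$ is constant. Thus every lattice vector of $\mathfrak t$ has a finite monodromy orbit, and the monodromy group is finite. It is trivial by Minkowski's lemma. ∎

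## 3. Monodromy and short vectors

### 3.1. The monodromy algebra

Fix $y_0\in Y$ and put $\Pi=\pi_1(Y,y_0)$. We identify flat bundles on $Y$ with their fibres at $y_0$, regarded as $\Pi$-modules. Let $\rho:\Pi\to\mathrm{GL}(\Lambda)$ be the monodromy. We may assume that the rank $k$ of $\Lambda$ is fixed. By (1.5), the operator $\rho(b)$ is bounded for each fixed $b\in\mathbb R\Pi$.

**Lemma 3.1.** *After passing to a subsequence, the following hold.*

1. *There are fixed elements $s_1,\dots,s_l\in\mathbb Z\Pi$ whose images span the radical of the algebra $\rho(\mathbb Q\Pi)$.*
2. *The quotient of $\rho(\mathbb Q\Pi)$ by its radical is a fixed semisimple algebra $\mathcal A$, and the map $\mathbb Q\Pi\to\mathcal A$ is fixed.*

**Proof.** Choose a finite symmetric generating set of $\Pi$. Let $\mathcal B$ be the set of words of length at most $k^2$. The span of the images of the words of length at most $j$ grows strictly with $j$ until it stabilizes. Hence $\rho(\mathcal B)$ spans $\rho(\mathbb Q\Pi)$.

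The traces of the words of length at most $3k^2$ are bounded integers, so we may assume that they are fixed. In characteristic zero, the radical of a matrix algebra is the kernel of its trace form. It is therefore the image of the fixed space
$$R=\{b\in\mathbb Q[\mathcal B]:\operatorname{tr}\rho(bb')=0\text{ for all }b'\in\mathcal B\}.$$
Take for the $s_j$ an integral basis of $R$.

The quotient algebra is $\mathbb Q[\mathcal B]/R$. Its multiplication is determined by the fixed numbers $\operatorname{tr}\rho(bb'b'')$, with $b,b',b''\in\mathcal B$. The generators of $\Pi$ belong to $\mathcal B$, so their images are fixed too. ∎

A subquotient of $Z$ is semisimple exactly when the radical annihilates it. It is then a module over $\mathcal A_{\mathbb R}=\mathcal A\otimes\mathbb R$.

### 3.2. Inessential vectors are not short

**Proposition 3.2.** *There is a fixed $c_0>0$ such that every nonzero $v\in\Lambda\cap Z^0$ has $|v|\ge c_0$.*

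**Proof.** If some $\rho(s_j)v$ is nonzero, replace $v$ by that vector, and repeat. The $k$-th power of the radical vanishes, so this stops after at most $k$ steps. We obtain a nonzero vector $v'\in\Lambda\cap Z^0$ that is annihilated by the radical and satisfies $|v'|\le C|v|$.

The submodule $W=\mathcal A_{\mathbb R}v'\subset Z^0$ is nonzero, rational and semisimple. Let $S$ be the component given by Proposition 2.2.

We claim that the monodromy along $S$ comes from a fixed finite list of subgroups of $\Pi$. By Fact 1.6, the function $y\mapsto\dim(W_y\cap j_y\mathfrak g_y)$ is constant on each stratum of $\hat Y$. Both $G$ and the fibres of $f$ are connected. So the preimage of $S$ in $\hat P$ is $f^{-1}(Y_S)$, where $Y_S$ is a path-connected union of strata of $\hat Y$. Flat sections over $S$ are the same as flat sections over $Y_S$.

There are only finitely many possible sets $Y_S$. Join each of them, by a fixed path, to a fixed lift of $y_0$. The image of $\pi_1(Y_S)$ is then a subgroup $\Pi_S\subset\Pi$ from a fixed finite list, as claimed. Parallel transport along the chosen path identifies the invariants $W^{\Pi_S}$ with $\mathfrak t_x$ for some $x\in S$.

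Since $\mathcal A$ is semisimple, the left ideal generated by the elements $\gamma-1$, for $\gamma\in\Pi_S$, has the form $\mathcal A(1-e)$ with $e$ idempotent. Hence
$$W^{\Pi_S}=eW=e\mathcal A_{\mathbb R}v'.$$
For each subgroup in the list, choose such an $e$, and choose finitely many elements of $\mathbb Z\Pi$ whose images span $e\mathcal A$. These choices are fixed.

The space $W^{\Pi_S}$ is nonzero, so one of these elements sends $v'$ to a nonzero lattice vector of $W^{\Pi_S}$. That vector has length at most $C|v|$. By (1.5), the space $\mathfrak t_x$ also contains a nonzero lattice vector of length at most $C|v|$. Fact 1.6(2) gives $C|v|\ge c$. ∎

### 3.3. Structure of the fibres

**Theorem 3.3.** *For all large $i$:*

1. *the fibres of $f$ are tori;*
2. *the flat bundle $Z$ is semisimple;*
3. *the space $Z^0$ is spanned by lattice vectors of bounded length.*

**Proof of 1.** By the Gauss equation, the fibre has bounded curvature. The scalar curvature of a left-invariant metric on $N$ is $-\frac14\sum_{b,b'}|[e_b,e_{b'}]|^2$, where $(e_b)$ is an orthonormal basis of the Lie algebra $\mathfrak n$. So the Lie bracket is bounded.

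The fibre admits a Riemannian submersion onto the flat torus $\Gamma[N,N]\backslash N$, which therefore has diameter at most $\varepsilon$. The lattice of this torus is generated by vectors of length at most $2\varepsilon$.

Suppose that $N$ has step $s\ge2$. Lift these generators to $\Gamma$. Some $s$-fold commutator of the lifts is nontrivial. It is central, and its logarithm $v$ is the corresponding $s$-fold bracket. This bracket depends only on the classes of its entries in $\mathfrak n/[\mathfrak n,\mathfrak n]$, so $|v|\le C\varepsilon^s$. But $v\in\Lambda\cap Z^0$ by Section 2.1. This contradicts Proposition 3.2 for large $i$.

**Proof of 2.** The fibre is now $Z_y/\Lambda_y$, so $\Lambda$ is generated by vectors of length at most $2\varepsilon$. If the radical is nonzero, then $\rho(s_j)v\ne0$ for some $j$ and one of these generators $v$.

The radical annihilates every semisimple subquotient of $Z$. Hence all the morphisms $\tau\kappa$ of Definition 2.1 annihilate $\rho(s_j)v$. This is a nonzero vector of $\Lambda\cap Z^0$ of length at most $C\varepsilon$, again contradicting Proposition 3.2.

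**Proof of 3.** Let $Z^1\subset Z^0$ be the smallest flat subbundle containing all the spaces $j_y(\mathfrak g_y)$. It is rational. By part 2, it has a rational flat complement $W$ in $Z^0$. For this $W$, every $\mathfrak t_x$ is zero. Proposition 2.2 forces $W=0$, so $Z^0=Z^1$.

Fix one point $y$ in each stratum of $Y$, a path from $y$ to $y_0$, and a basis of the integer lattice of the torus $G_y^0$. Apply $j_y$ to these bases and transport the results to $y_0$. By Fact 1.6 and (1.5), we obtain lattice vectors of bounded length which generate $Z^1$ as an $\mathcal A_{\mathbb R}$-module. Their images under a fixed finite subset of $\mathbb Z\Pi$ spanning $\mathcal A$ are the required vectors. ∎

## 4. Expanding the fibres

From now on, $i$ is large. The lattice in $Z^0$ already has bounded geometry. We will rescale a complement of $Z^0$.

### 4.1. A uniform splitting

**Lemma 4.1.** *After passing to a subsequence, there is a flat splitting $Z=Z^0\oplus Z'$ with the following properties.*

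1. *The projection $q:Z\to Z'$ is bounded.*
2. *There is a flat isomorphism, bounded and with bounded inverse, from $Z'$ to a fixed flat bundle $Q\to Y$ with a fixed metric.*
3. *There is a flat automorphism $\zeta$ of $Z$, preserving $Z'$ and equal to the identity on $Z^0$, such that every torus $Z_y/\zeta\Lambda_y$ has diameter at most $C$ and volume at least $c$.*

**Proof.** By (1.5), it suffices to work at $y_0$.

The algebra $\mathcal A_{\mathbb R}$ is a product of matrix algebras over $\mathbb R$, $\mathbb C$ and $\mathbb H$. It is spanned by a fixed finite group $\mathcal K$ of units: in each factor, take the monomial matrices whose nonzero entries are the standard basis elements of the division algebra, up to sign.

Average the inner product of $Z$ over $\mathcal K$. The elements of $\mathcal K$ act by bounded operators, so the new inner product is uniformly equivalent to the old one. We use the new one for the rest of this proof. The orthogonal complement $Z'$ of $Z^0$ is $\mathcal K$-invariant, and hence is a submodule. This proves part 1.

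The image $\mathcal O$ of $\mathbb Z\Pi$ in $\mathcal A$ is fixed. It is an order, since it spans $\mathcal A$ and acts faithfully on $\Lambda$. The Jordan–Zassenhaus theorem [Re, Theorem 26.4] states that an order in a semisimple $\mathbb Q$-algebra has only finitely many isomorphism classes of lattices of a given rank. We may therefore assume that $q\Lambda\cong\Lambda/(\Lambda\cap Z^0)$ is isomorphic to a fixed $\mathcal O$-lattice $\Lambda_*$.

Put $Q=\Lambda_*\otimes\mathbb R$, with a fixed $\mathcal K$-invariant inner product. Let $\psi:Z'\to Q$ be a module isomorphism with $\psi(q\Lambda)=\Lambda_*$. The isometric factor $\psi_0$ in the polar decomposition of $\psi$ commutes with $\mathcal K$. It is thus a module isomorphism, which proves part 2.

Define $\zeta=\psi_0^{-1}\psi$ on $Z'$, and $\zeta=\mathrm{id}$ on $Z^0$. The projection of $\zeta\Lambda$ to $Z'$ is isometric to the fixed lattice $\Lambda_*$. The intersection of $\zeta\Lambda$ with $Z^0$ is $\Lambda\cap Z^0$. This lattice has bounded covering radius by Theorem 3.3(3), and its covolume is bounded below by Proposition 3.2.

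The covering radius of $\zeta\Lambda$ is at most the sum of the covering radii of these two lattices. Its covolume is the product of their covolumes. This proves part 3. ∎

### 4.2. A closed connection form

**Lemma 4.2.** *There is a closed invariant form $\tau\in\Omega^1(M;Z')$ with $\tau\kappa=q$ whose pullback to $P$ is bounded.*

**Proof.** By the definition of $Z^0$, a finite direct sum of closed invariant forms gives a form $\tau_0$, with values in a semisimple bundle $E$, such that $\ker(\tau_0\kappa)=Z^0$. The injection $\tau_0\kappa:Z'\to E$ has a flat left inverse. Composing $\tau_0$ with it gives a closed invariant form $\tau_1$ with $\tau_1\kappa=q$. We now modify $\tau_1$ to make it bounded.

Let $\vartheta\in\Omega^1(P;Z)$ be the orthogonal projection onto the fibres of $f$. It is invariant under $T$ and $G$. Write $d\vartheta=f^*F$. By Theorem 1.4(3), the curvature $F$ is bounded, and $|\vartheta(X)|\le C|X|$ for $X\in\mathfrak g$.

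On $P$, the form $\tau_1-q\vartheta$ is $T$-invariant and vanishes on the fibres of $f$. So
$$\tau_1=q\vartheta+f^*\eta$$
for some $G$-invariant form $\eta\in\Omega^1(Y;Z')$. Since $\tau_1$ is closed and is pulled back from $M$,
$$d\eta=-qF,\qquad f^*\eta(X)=-q\vartheta(X)\quad(X\in\mathfrak g).\tag{4.3}$$
The right sides are bounded.

Identify $Z'$ with $Q$ by Lemma 4.1. The group $G$ acts on $Q$ by parallel transport, and we choose the fixed metric on $Q$ to be $G$-invariant. The Hodge decomposition of the fixed elliptic complex $\Omega^*(Y;Q)$ gives
$$\eta=\eta_1+\eta_2+d\sigma,$$
where $\eta_1$ is coexact, $\eta_2$ is harmonic, and $\eta_1,\eta_2,\sigma$ are $G$-invariant. For $s>\dim Y$, elliptic regularity and the Sobolev embedding give
$$\|\eta_1\|_\infty\le C\|\eta_1\|_{W^{1,s}}\le C\|d\eta\|_{L^s}\le C.$$

A $G$-invariant section is parallel along the orbits, so $d\sigma(X)=0$ for $X\in\mathfrak g$. By (4.3), the map $X\mapsto\eta_2(X)=\eta(X)-\eta_1(X)$ is therefore bounded.

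Now $h\mapsto(X\mapsto h(X))$ is a fixed linear map on the finite-dimensional space of $G$-invariant harmonic $1$-forms. It has a bounded right inverse on its image. So there is a bounded $G$-invariant harmonic form $\eta_2'$ with $\eta_2'(X)=\eta_2(X)$ for all $X\in\mathfrak g$.

The form $\eta_1+\eta_2'$ is bounded and still satisfies (4.3). Hence
$$\tau=q\vartheta+f^*(\eta_1+\eta_2')$$
is closed, bounded, invariant under $T$ and $G$, and zero on the $G$-orbits. It descends to the required form on $M$. ∎

### 4.3. The new metric

On $TM$, and likewise on $TP$, define
$$\Phi=\mathrm{id}+\kappa\circ(\zeta-\mathrm{id})\circ\tau.$$
The tangent bundle splits as $\ker\tau\oplus\kappa Z'$. The map $\Phi$ is the identity on the first summand and acts by $\zeta$ on the second. So $\Phi$ is invertible, and $\det\Phi=\det\zeta$ is constant. Put
$$\tilde g=g(\Phi\,\cdot\,,\Phi\,\cdot\,),$$
and modify the metric of $P$ in the same way. For a differential form $\alpha$, write $\Phi^*\alpha=\alpha(\Phi\,\cdot\,,\dots,\Phi\,\cdot\,)$.

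**Proposition 4.4.** *The metric $\tilde g$ has the following properties.*

1. *It has bounded curvature, bounded diameter, and volume at least $c$.*
2. *For every invariant form $\alpha$, we have $\Delta_{\tilde g}\Phi^*\alpha=\Phi^*\Delta_g\alpha$.*

**Proof.** Fix $x\in M$ and trivialize $Z$ by flat sections near $x$. Since $\tau$ is closed, we can write $\tau=dt$ there, where $t$ is $Z'$-valued and $t(x)=0$. Let $\phi_\xi$ be the time-one flow of $\kappa\xi$. Near $x$, define
$$\Psi(x')=\phi_{(\zeta-\mathrm{id})t(x')}(x').$$
The fields $\kappa\xi$ commute, so
$$d\Psi_{x'}=d\phi_\xi\circ\Phi_{x'},\qquad\text{where }\xi=(\zeta-\mathrm{id})t(x').$$
The maps $\phi_\xi$ preserve $g$ and every invariant form. Therefore $\Psi$ is a local diffeomorphism satisfying
$$\Psi^*g=\tilde g,\qquad \Psi^*\alpha=\Phi^*\alpha\quad\text{for invariant }\alpha.$$
Thus $\tilde g$ is locally isometric to $g$, which gives the curvature bound. Since $\Delta_g\alpha$ is invariant whenever $\alpha$ is, part 2 follows as well.

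For the diameter, work on $P$. The projection $P\to M$ is $1$-Lipschitz for the modified metrics, because it intertwines the two maps $\Phi$. We have $\Phi\kappa=\kappa\zeta$, so the fibre over $y$ is now isometric to $Z_y/\zeta\Lambda_y$. Its diameter is bounded by Lemma 4.1.

A unit tangent vector to $Y$ has a bounded horizontal lift $U$. By Lemma 4.2, the vector $U-\kappa\tau(U)$ is another bounded lift. It lies in $\ker\tau$, where the metric has not changed. So any two fibres are joined by a path of bounded length for the new metric. This bounds the diameter.

Finally, Theorem 1.4(3), the coarea formula and (1.5) show that the original volumes $\operatorname{Vol}(M,g)$, $\operatorname{Vol}(P)$ and $\operatorname{Vol}(Z_{y_0}/\Lambda_{y_0})$ are uniformly comparable. Hence
$$\operatorname{Vol}(M,\tilde g)=|\det\zeta|\operatorname{Vol}(M,g)\ge c\operatorname{Vol}(Z_{y_0}/\zeta\Lambda_{y_0})\ge c.\qquad∎$$

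## 5. Invariant forms and small eigenvalues

### 5.1. Low eigenforms are invariant

The next lemma is a version of results in [CC2], [Lo1], [Lo2] and [Ja1, Chapter 5]. We include a proof for our setting.

**Lemma 5.1.** *For large $i$, every eigenform of $(M,g)$ with eigenvalue at most $1$ is invariant.*

**Proof.** Let $\xi\in Z_x$ be a unit vector, extended to a flat section along a unit-speed geodesic from $x$. Then $\kappa\xi$ is a Jacobi field along this geodesic. By (1.5), it is bounded on $[0,1]$. The Jacobi equation and the curvature bound give $|\nabla\kappa\xi|(x)\le C$. Consequently, every form $\alpha$ satisfies
$$|\mathcal L_{\kappa\xi}\alpha|\le C(|\nabla\alpha|+|\alpha|)\quad\text{at }x.$$

Suppose that $\alpha$ has average zero, and pull it back to $\hat M$. For each $x$, the function $t\mapsto(t^*\alpha)_x$ has mean zero on the flat torus $Z_x/\Lambda_x$. This torus has diameter at most $\varepsilon$, so its first positive eigenvalue is at least $\pi^2/\varepsilon^2$.

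Apply the Poincaré inequality on this torus and integrate over $x$. The torus acts isometrically, so for pointwise orthonormal bases $(\xi_b)$ of $Z$ we obtain
$$\|\alpha\|_2^2\le\varepsilon^2\int\sum_b|\mathcal L_{\kappa\xi_b}\alpha|^2\le C\varepsilon^2\big(\|\nabla\alpha\|_2^2+\|\alpha\|_2^2\big).$$
The Weitzenböck formula and the curvature bound then give
$$\|\alpha\|_2^2\le C\varepsilon^2\big(\langle\Delta\alpha,\alpha\rangle+\|\alpha\|_2^2\big).$$

Averaging commutes with $\Delta$. So the difference between an eigenform and its average lies in the same eigenspace and has average zero. If the eigenvalue is at most $1$ and $\varepsilon$ is small, the last inequality forces this difference to vanish. ∎

### 5.2. Proof of Theorems 6 and 7

Suppose that Theorem 6 or the first assertion of Theorem 7 fails. Then there is a sequence of Lefschetz manifolds $(M_i,g_i)\in\mathcal M(n,a,D)$ with one of two properties:

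- $\lambda_{p,1}(M_i,g_i)\to0$ for some $p$;
- $M_i$ has no metric with $|K|\le i$, diameter at most $i$, and volume at least $1/i$.

In both cases the volumes tend to zero, by Theorem 2 in the first case and immediately in the second. Sections 1.2 to 5.1 therefore apply to a subsequence. Proposition 4.4(1) rules out the second case.

In the first case, we use Dodziuk's theorem [Do]: uniformly bi-Lipschitz metrics have uniformly comparable Hodge eigenvalues. By Theorem 1.4(4), the quotient metrics $g$ also satisfy $\lambda_{p,1}(M_i,g)\to0$.

By Lemma 5.1, the corresponding eigenforms are invariant for large $i$. By Proposition 4.4(2), the same positive numbers are eigenvalues of $(M_i,\tilde g)$. These manifolds have bounded curvature, bounded diameter, and volume bounded below. This contradicts Theorem 2.

The finiteness statement in Theorem 7 follows by applying Theorem 2 to the metrics $\tilde g$. Theorem 5 and the homotopy invariance of Definition 4 give the statements about Kähler homotopy types. ∎

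**Remark 5.2.** The spectrum of $M$ on $p$-forms is contained in that of $M\times S^1$. So Theorem 6 also applies to odd-dimensional manifolds $M$ for which $M\times S^1$ is Lefschetz.

### 5.3. Questions

The proof uses compactness, and gives no value for the constant in Theorem 6.

**Question 5.3.** *Can $c(n,a,D)$ be made explicit?*

Example 1.3 shows that a lower curvature bound does not suffice for arbitrary metrics on a Kähler manifold. It leaves open the case in which the metric itself is Kähler.

**Question 5.4.** *For Kähler metrics, does Theorem 6 hold with only a lower bound on sectional curvature and an upper bound on diameter?*
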